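\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}[1]{\,\frac{d#1}{2\pi i}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{On quadratic characters with non-negative partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baker and Montgomery proved that almost every primitive quadratic character has a negative partial sum. We prove, unconditionally, that there are infinitely many exceptions: $X^{1-o(1)}$ such characters of conductor at most $X$ have all their partial sums non-negative. We construct a weight on the family under which a suitably mollified character sum is close to constant on all scales at once, and we bound the weight of a sign change by second moments.
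\end{abstract}

\section{Introduction}
Let $\chi$ be a primitive quadratic character of conductor $q$, and put
\[
S(x)=\sum_{n\le x}\chi(n).
\]
We say $\chi$ is \textit{positive} if $S(x)\ge0$ for all $x$. For such $\chi$, partial summation shows that the Fekete polynomial $\sum_{n<q}\chi(n)t^n$ is positive on $(0,1)$, and that every truncation of the series $L(\sigma,\chi)$ is positive for $\sigma>0$. Small examples are plentiful, but Baker and Montgomery \cite{BM} showed that positive characters have density zero. Quantitative upper bounds are due to Kalmynin \cite{Ka} and to Klurman, Lamzouri and Munsch \cite{KLM}, who also report a stronger one announced by Angelo, Soundararajan and Xu.

The question we address is whether there are infinitely many positive characters. See \cite{BCC,Ka,Ku} for the case of prime conductor. In \cite{KLM} a heuristic in favor of infinitude is given, and $X^{1-o(1)}$ Fekete polynomials are found with no zero in $(0,1-(\log X)^{-\sqrt e+\eps})$. Conrey and Soundararajan \cite{CS} proved the weaker property $L(\sigma,\chi)>0$ for a positive proportion of the characters $\chi_{-8m}$.

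\begin{theorem}\label{main}
There are $X^{1-o(1)}$ odd squarefree $m\le X$ such that
\[
\sum_{n\le N}\chi_{-8m}(n)>0\qquad\text{for all }1\le N\le 8m-2.
\]
In particular there are infinitely many positive characters.
\end{theorem}

\paragraph{Note} We do not treat prime conductors.

\medskip
Let $\mathcal F(X)$ be the set of $\chi_{-8m}$ with $m$ odd and squarefree and $X/2\le q=8m\le X$. The theorem comes from the following lemma, in which $x$ runs over the half-integers $3/2,5/2,\dots$ up to $q/2$, and $y=\min(x,q/x)$.

\begin{lemma}\label{tech}
There are probability measures $\bP$ on $\mathcal F(X)$ such that, for every small fixed $\delta>0$, as $X\to\infty$:
\begin{itemize}
\item[(A)] for any fixed $c>0$, every set of at most $X^{1-c}$ characters has measure $o(1)$;
\item[(B)] with probability at least $1/25$, the sums $S(x)$ with $y\ge X^{\delta/2}$ are non-zero and have the same sign;
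\item[(C)] with probability $1-O(\log^{-2}(1/\delta))-o(1)$, the sums $S(x)$ with $y\le X^\delta$ are positive.
\end{itemize}
\end{lemma}

For small $\delta$ the events in (B) and (C) occur together with probability at least $1/50$. Since $S(q-1-N)=S(N)$, Theorem \ref{main} follows from (A).

The weight behind $\bP$ is a resonator in the sense of \cite{So2}. It gives the primes of size $X^v$ a bias that increases as $v\to0$, so that the chances of a sign change on the various scales are summable. Forcing $\chi(p)=1$ at small primes is suggested in \cite{KLM} and is studied for random functions in \cite{Ku}. Our mean values follow Soundararajan's method \cite{So1}. The determinants of Section 4 are analogues of known formulas for ratios of characteristic polynomials \cite{BOS,CFZ}. We detect zeros by mollifiers and a Sobolev inequality, in the spirit of \cite{CS,Ha}. We pass between scales by variation diminishing \cite{Kar}, which \cite{BM} used to produce sign changes.

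\section{Preliminaries}
\subsection{Standard estimates}
Let $\sum^*$ run over the primitive quadratic characters of conductor at most $T$. Heath-Brown \cite{HB} proved that, for $\sigma\ge1/2$,
\begin{gather}
{\sum}^*\Big|\sum_{n\le N}c_n\chi(n)\Big|^2\ll(TN)^{o(1)}(T+N)\sum_{n_1n_2=\square}|c_{n_1}c_{n_2}|,\label{sieve}\\
{\sum}^*|L(\sigma+it,\chi)|^4\ll(T(1+|t|))^{1+o(1)}.\label{fourth}
\end{gather}
By \eqref{sieve} and the approximate functional equation, the second moment is $\ll(T+\sqrt{T(1+|t|)})^{1+o(1)}$. The Vinogradov--Korobov region gives, for large $Y$,
\begin{equation}\label{VK}
\sum_{Y<p\le Y^2}\frac{1-\cos(t\log p)}p\gg\min(1,t^2\log^2Y),\qquad |t|\le\exp(\log^{5/4}Y).
\end{equation}
For real $f\in C^1[u',u'']$ we have
\begin{equation}\label{sob}
\max f^2\le\frac{f(u')^2+f(u'')^2}2+\int_{u'}^{u''}|ff'|.
\end{equation}

\subsection{The weight}
Fix $K=10^3$, $w=10^{10}$, $\eta=10^{-4}$ and $U=0.49$. For $j\ge0$ put $w_j=16^jw$, $K_j=(j+1)K$ and $k_j=K_0+\dots+K_j$. Define
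\[
a(v)=\frac12\sum_jK_je^{-w_jv},\qquad
B(s)=\prod_j\Big(1+\frac s{w_j}\Big)^{-K_j}.
\]
Then $\log B(s)=\int_0^\infty2a(v)(e^{-sv}-1)\,dv/v$, and $a(v)\asymp\log^2(1/v)$ as $v\to0$. The function $B$ is the Laplace transform of a probability density $b$ on $(0,\infty)$, which is positive and log-concave. Put
\[
\ell=1+\sum_jK_j/w_j<1+2\cdot10^{-7},\qquad 3\tau=1+\sum_jK_j/w_j^3<1+10^{-26}.
\]
Define $\cL$ by $e^{\ell\cL}=\sqrt X$, and let
\[
Z=\sqrt\cL,\qquad v_p=\frac{\log p}\cL,\qquad D(s)=L(\tfrac12+s/\cL,\chi).
\]
A Dirichlet polynomial has \textit{degree} $d$ if it is supported on $n\le e^{d\cL}$. Integrals of Dirichlet series along vertical lines are read termwise.

Let $g_\eps$ be the Laplace transform of a symmetric Gevrey probability density on $[0,\eps]$, so that $g_\eps(s)\ll\exp(-c_\eps|s|^{1/2})$ for $\re s\ge0$. We use two small parameters $\eps_0,\eps$, and the even function $g(s)=e^{\eps_0s/2}g_{\eps_0}(s)$. They are chosen in the order $\eps_0,\delta,\eps$, and then $X\to\infty$. Put
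\begin{gather*}
M(u)=\int D(s)e^{us}g_\eps(s)\dd s,\qquad M_0(u)=\int D(s)e^{us}\frac{g_\eps(s)}{B(s)}\dd s,\\
\Lambda_u=\int D(\alpha)e^{u\alpha}\frac{g(\alpha)}\alpha\dd\alpha .
\end{gather*}
Both $M(u)$ and $M_0(u)$ have degree $u$, and $M=M_0*b$. We will see that $M(u)$ is a smooth version of $S(x)/\sqrt x$ at $y=e^{u\cL}$. Write $\Lambda=\Lambda_\ell$ and $\Lambda^\flat=\Lambda_{1-2\eta}$. Let $A$ be $M_0(U)$ with $\eps_0$ in place of $\eps$, and put
\[
P=\Lambda A .
\]
Next let $\vartheta(\zeta)=\exp\big(60K(1-\sqrt{1+\zeta/w})\big)$ and
\[
R_\zeta=\prod_{p>Z}\Big(1+a(v_p)e^{-\zeta v_p}\frac{\chi(p)}{\sqrt p}\Big),\qquad
R=\int_{(1)}R_\zeta\frac{\vartheta(\zeta)e^{\eta\zeta}}\zeta\dd\zeta .
\]
Then $R$ has degree $\eta$. Its coefficients are $\ll n^{-1/2+o(1)}$, because $a(v_p)\ll\log^2p$ for $p>Z$. Put
\[
\Pi=\prod_{2<p\le Z}\frac{\chi(p)+\chi(p)^2}2,\qquad W=\Pi R^2,\qquad W_{\zeta,\zeta'}=\Pi R_\zeta R_{\zeta'} .
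\]
Fix a smooth $\Upsilon\ge0$ of integral $1$ supported in $(1/2,1)$. Define
\[
\langle F\rangle=\frac{16}X\sum_{\chi\in\mathcal F(X)}\Upsilon(q/X)F(\chi),\qquad
\bP(\mathcal E)=\frac{\langle WP^21_{\mathcal E}\rangle}{\langle WP^2\rangle}.
\]
We will find that $\langle WP^2\rangle=X^{o(1)}$. By \eqref{fourth} and \eqref{sieve}, $\langle\Lambda^4\rangle$ and $\langle(AR)^8\rangle$ are at most $X^{o(1)}$. So H\"older's inequality gives (A). It also gives
\begin{equation}\label{Asmall}
\bP(|A|\le X^{-1/10})=o(1).
\end{equation}

\section{Mean values}
\subsection{Poisson summation}
For complex $\nu$, let $\bE_\nu$ be the product over odd $p$ of the complex measures with masses
\[
\frac12\Big(1-\frac1p\Big)\pm\frac{p^\nu-p^{-\nu}}{2\sqrt p}\ \text{ at }\chi(p)=\pm1,\qquad
\frac1p-p^{2\nu-2}\ \text{ at }\chi(p)=0 .
\]
Put $\tilde\Upsilon(\xi)=\int(\cos2\pi\xi x+\sin2\pi\xi x)\Upsilon(x)\,dx$ and
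\[
\Omega(\nu)=16^\nu(2^{1-2\nu}-1)\zeta(2\nu)\int_0^\infty\tilde\Upsilon(-\xi)\xi^{\nu-1}d\xi .
\]
This is holomorphic for $\re\nu>0$, decays rapidly on vertical lines, and is $-1/(2\nu)+O(1)$ near $0$.

\begin{lemma}\label{poisson}
For $i=1,2$ let $A_i=\int\varphi_i(\alpha)D(\alpha)\,d\alpha/2\pi i$. Here $\varphi_i$ is holomorphic for $\re\alpha\ge1/2$ and is $\ll_nN_i^{\re\alpha/\cL}(1+|\alpha\pm it\cL|)^{-n}$ for every $n$. Let $Q=\sum_{l\le H}\gamma_l\chi(l)l^{-1/2}$ with $|\gamma_l|\le X^{o(1)}$. Assume either
\begin{itemize}
\item[(a)] $t=0$, $N_1N_2H\le X^{2-c}$ and $H\le X^{1-c}$; or
\item[(b)] $|t|\le2X^{2/3}$, $N_i\le X^{6/7}$ and $H\le X^{1/100}$.
\end{itemize}
Put $\mathcal D=D(\alpha_1)D(\alpha_2)Q$. Then, up to $O(X^{-c'})$ with $c'=c'(c)>0$, $\langle A_1A_2Q\rangle$ is the integral against $\varphi_1\varphi_2$, on $\re\alpha_1=1/2$ and $\re\alpha_2=3/2$, of
\begin{equation}\label{three}
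\bE_0\mathcal D-\sum_{i=1,2}\Omega(\alpha_i/\cL)X^{-\alpha_i/\cL}\operatorname*{Res}_{\nu=\alpha_i/\cL}\bE_\nu\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
We suppress factors $X^{o(1)}$. By Section 2.1, the sum of $|Q|$ times two $L$-values at the relevant heights, over characters of conductor at most $T$, is $\ll\mathcal S(T)$. Here
\[
\mathcal S(T)=T+\sqrt{TH}\ \text{ in (a)},\qquad \mathcal S(T)=\sqrt H\big(T+\sqrt{T(1+|t|)}\big)\ \text{ in (b)}.
\]
Write $\mu^2(m)=\sum_{d^2|m}\mu(d)$, and split at $Y=X^{c/10}$ in (a) and $Y=X^{1/50}$ in (b). The terms $d>Y$ contribute $\ll X^{-1}\sum_{Y<e\le\sqrt X}\mathcal S(X/e^2)$, which saves a power of $X$. By \cite[Lemma 2.6]{So1}, the other terms replace $\langle\chi(n)\rangle$, for odd $n$, by
\[
\sum_{d\le Y,\ (d,2n)=1}\frac{\mu(d)}{d^2n}\sum_k(-1)^kG_k(n)\tilde\Upsilon\Big(\frac{-kX}{16d^2n}\Big).
\]
The Gauss sum $G_k(n)$ is multiplicative in $n$ \cite[Lemma 2.3]{So1}. If $p^e\|k$, then $G_k(p^j)$ is $\phi(p^j)$ for even $j\le e$. For $j=e+1$ it is $-p^e$ if $j$ is even, and $(\frac{k/p^e}p)p^{e+1/2}$ if $j$ is odd. Otherwise it is $0$.

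For $k\ne0$ write $\tilde\Upsilon$ as a Mellin integral in a variable $\nu$.

\emph{Squares.} The values above give
\[
(1-p^{-2\nu})p^{j\nu}\sum_{i\ge0}\frac{G_{p^{2i}}(p^j)}{p^{2i\nu+j}}=
\begin{cases}1-1/p&j>0\text{ even},\\(p^\nu-p^{-\nu})/\sqrt p&j\text{ odd}.\end{cases}
\]
Move to $\re\nu=1/(4\cL)$ and complete the sum over $d$, at a cost $O(1/Y)$. Then $k=0$ and $k=\square$ contribute
\[
\bE_0(A_1A_2Q)+\int\Omega(\nu)X^{-\nu}\bE_\nu(A_1A_2Q)\dd\nu .
\]
The Euler products show that $\bE_\nu\mathcal D/\prod_i\zeta(1+\alpha_i/\cL-\nu)$ is holomorphic for $0<\re\nu\le1/10$, and is $\ll H^{1/10}$ there. Moving to $\re\nu=1/10$ gives \eqref{three}, with an error $\ll(H(1+|t|)/X)^{1/10}$.

\emph{Non-squares.} Let $\chi_k=(\frac k\cdot)$. The sums over the variables of $A_1,A_2$ give $\prod_iL(1+\alpha_i/\cL-\nu,\chi_k)$ times a correction. We move $\alpha_i$ so that the arguments have real part just above $1/2$. Write $l=l_1l_2$, where $l_2|(3k)^\infty$ and $(l_1,3k)=1$. Relative to the generic size $\sqrt n$ of $G_k(n)$, the primes not dividing $l_1$ give a correction $\ll l_2^{1/2}$. Only squarefree $l_1$ occur. Each $p|l_1$ gives $c_1\chi_k(p)+c_2\chi_k(p)^2$, where $c_1\ll1$ and $c_2\ll p^{-1/2}$ do not depend on $k$.

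Expand, and take the primes carrying $c_2$ outside by the triangle inequality. In (a), write $k=k'j^2$ with $k'$ squarefree, fix $j$, and apply Cauchy's inequality over the pairs $(k',l_2)$. Each $k$ admits $X^{o(1)}$ values of $l_2$, and each $l_2$ forces its primes not dividing $3j$ to divide $k'$. So \eqref{sieve} and \eqref{fourth} again give $\mathcal S(T)$ for $|k|\asymp T$. In (b), sum over $l$ trivially. With $T_d=d^2N_1N_2H/X$, the range $|k|\asymp T$ therefore contributes
\[
\ll d^{-2}(N_1N_2H)^{-1/2}(T_d/T)^{\re\nu}\mathcal S(T).
\]
Take $\re\nu=1/2$ for $T\le T_d$ and $\re\nu=2$ otherwise. The total is $\ll Y\sqrt{N_1N_2H}/X+\sqrt{H/X}$ in (a), and $\ll YH\sqrt{N_1N_2}/X+\sqrt{H(1+|t|)/X}$ in (b).
\end{proof}

\subsection{Euler products}
Our polynomials $Q$ are Mellin integrals, so we need \eqref{three} for
\[
\mathcal D=W_{\zeta,\zeta'}\prod_iD(s_i)^{e_i},\qquad e_i=\pm1,\quad\sum e_i=4 .
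\]
Here $\alpha_1,\alpha_2$ are among the $s_i$, the other $s_i$ have real part $5/2$ or $3$, and $\re\zeta=\re\zeta'=1$. Put $\tilde a=a(v)(e^{-\zeta v}+e^{-\zeta'v})$ and
\begin{gather*}
\beta(s)=\exp\int_0^\infty(\tilde a-2a)e^{-sv}\frac{dv}v,\qquad
N_{\zeta,\zeta'}=\exp\int_0^\infty a^2(e^{-(\zeta+\zeta')v}-1)\frac{dv}v,\\
\cZ=N_{\zeta,\zeta'}\prod_i(\beta B)(s_i)^{e_i}(2s_i)^{-e_i(e_i+1)/2}\prod_{i<j}(s_i+s_j)^{-e_ie_j}.
\end{gather*}
Let $\mathbb P$ be the product probability measure which at each prime is proportional to $\bE_0$ weighted by $W_{0,0}D(1)^4$. Under $\mathbb P$ we have $\chi(p)=1$ for $2<p\le Z$. For $p>Z$, $\chi(p)$ has non-negative mean
\[
c_pp^{-1/2}+O((1+c_p^3)p^{-3/2}),\qquad c_p=2a(v_p)+4e^{-v_p}.
\]
Write $\|\cdot\|_n$ for the norm of $L^n(\mathbb P)$, and $h(s)=\min(2+|s|,\cL)$.

\begin{lemma}\label{euler}
There is $\cN=X^{o(1)}$ with the following properties.
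\begin{itemize}
\item[(i)] As $X\to\infty$, \eqref{three} divided by $\cN$ tends to
\[
\cZ+\sum_{i=1,2}e^{-2\ell\alpha_i}\cZ|_{\alpha_i\to-\alpha_i}.
\]
\item[(ii)] For $|s_i|\le X$ and any $n$, \eqref{three} is
\[
\ll_n\cN\exp(C|\zeta|^{1/4}+C|\zeta'|^{1/4})\prod_{e_i=1}h(s_i)^{-n}\prod_{e_i=-1}\exp(C|s_i|^{1/4}).
\]
\item[(iii)] If $\mathcal D$ is multiplied by a function $G$ of the $\chi(p)$ with $p\le X$, then (ii) holds with an extra factor $\|G\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\cN$ by requiring $\bE_0(W_{0,0}D(1)^4)=\cN\cZ$ at $s_i=1$, $\zeta=\zeta'=0$. Put $v=v_p$, $f_k=\sum e_ie^{-ks_iv}$ and $f_0=p^\nu-p^{-\nu}$. For $p>Z$, the logarithm of the local factor of $\bE_\nu\mathcal D$ is
\[
\frac1p\Big(a^2e^{-(\zeta+\zeta')v}+\tilde a(f_1+f_0)+f_1f_0+\frac{f_1^2+f_2}2\Big),
\]
up to errors whose sum is $o(1)$. Subtract its value at the point defining $\cN$. The terms free of $a$ give quotients of zeta values near $1$. By the prime number theorem, the others give the integrals defining $N_{\zeta,\zeta'}$ and $\beta B$. For $p\le Z$ the product of the ratios of local factors tends to $1$. At $\nu=\alpha_i/\cL$, adding $f_0$ changes $\alpha_i$ to $-\alpha_i$ in $f_1$. Together with $\Omega(\nu)\sim-1/(2\nu)$ this gives (i).

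For (ii), the zeta factors cost $\prod h(s_i)^C$. Replacing $\tilde a$ by $2a$ costs
\[
\exp O\Big(\int a(v)e^{3v}\min(1,(|\zeta|+|\zeta'|)v)\frac{dv}v\Big),
\]
which is acceptable. A variable with $e_i=-1$ costs $\exp O(\log^3(2+|s_i|))$ at $p>Z$ and $\exp O(|s_i|^{1/4})$ at $p\le Z$. A variable with $e_i=1$ costs at most $h(s_i)^C$ at $p\le Z$. It gains $\exp(-c\log^2h(s_i))$ at $p>Z$, by \eqref{VK} with $\log Y=\cL\max(1/|s_i|,\cL^{-1/10})$.

For (iii), normalize the local complex measure at $Z<p\le X$ to have mass $1$. Its density with respect to $\mathbb P$ has square norm $1+O(|\tilde a+f_1+f_0-c_p|^2/p)$, up to summable errors. The product of these norms is $\ll\exp O(\log^5(2+|\zeta|+|\zeta'|))\prod h(s_i)^C$. Apply Cauchy's inequality.
\end{proof}

The decay of $g_\eps$ and $\vartheta$ makes the range $|s_i|>X$ negligible, and lets us take the limit (i) under the integrals.

\section{Inner products}
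Put
\[
\|F\|^2=\frac{64}\tau\limsup_{X\to\infty}\frac{\langle W|F|^2\rangle}{\cN}.
\]
Then $\bP(|F|\ge t|P|)\le t^{-2}\|F\|^2/\|P\|^2+o(1)$. In the limit formula, move $\zeta,\zeta'$ to $\re\zeta=-w/4$. We call the residue at $\zeta=\zeta'=0$ the \textit{main part}; in it $\beta=N_{\zeta,\zeta'}=1$. Lemma \ref{trunc} will show that the rest is negligible.

\subsection{Multiples of $\Lambda$}
\begin{lemma}\label{cubic}
Let $A_1=A_2=\Lambda$, and let $Q$ be a Mellin integral as above of degree at most $2-\eta$. Integrating Lemma \ref{euler}(i) over $\alpha_1,\alpha_2$ gives
\[
\frac{\beta(0)^2}{12}\,\cZ\prod_is_i^{-2e_i}\cdot\big((r-p_1)^3+p_3+m\big).
\]
Here $\cZ$ and $p_k=\sum e_is_i^{-k}$ involve only the remaining variables, $r=\ell-\int\tilde a\,dv$ and $m=\frac12\int\tilde av^2dv$. In the main part, $r=1$ and $m=3\tau-1$.
\end{lemma}

\begin{proof}
We may add the fourth term, in which both $\alpha_i$ change sign. Indeed its total integral is $0$, as one sees by moving all variables, including $\zeta,\zeta'$, to the right together. Put $f(\alpha)=e^{\ell\alpha}(\beta B)(\alpha)\prod(\alpha+s_i)^{-e_i}=\sum f_n\alpha^n$. The integrand is now $\cZ g(\alpha_1)g(\alpha_2)/(4\alpha_1\alpha_2)$ times
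\[
\sum_{\pm,\pm}\frac{f(\pm\alpha_1)f(\pm\alpha_2)}{(\pm\alpha_1)(\pm\alpha_2)(\pm\alpha_1\pm\alpha_2)} .
\]
This sum is even in each variable and holomorphic for $|\re\alpha_i|<2$. So each integral is half of the residue at $0$. The value of the sum at the origin is
\[
4(f_1f_2-f_0f_3)=\tfrac43f_0^2\big((\log f)'(0)^3-\tfrac12(\log f)'''(0)\big).\qedhere
\]
\end{proof}

Take $\re z=5/2$ and $\re s=\re\omega=3$. Below, a hat denotes the two-sided transform defined by $\psi(\xi)=\int\hat\psi(z)e^{-z\xi}dz/2\pi i$. The variables $\xi,x,y$ correspond to $z,s,\omega$. We write
\begin{align*}
[\psi]&=\Lambda\int\Gamma_0(z)D(z)\dd z,&\hat\psi&=\frac{2\Gamma_0B(z)}{z^3},\\
[\Theta]&=\Lambda\iiint\Gamma\,\frac{D(z)D(s)}{D(\omega)}\frac{dz\,ds\,d\omega}{(2\pi i)^3},&
\hat\Theta&=\frac{\Gamma B(z)B(s)\,\omega^2(\omega^2-z^2)}{B(\omega)\,z^3s^3(s^2-z^2)}.
\end{align*}
Apart from smoothing, $\Lambda M_0(u)=[(u-\xi)_+^2]$. For $\psi$ vanishing on $[1,\infty)$, put
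\[
\psi^\perp(\xi)=\psi(\xi)-\frac{1-\xi}\tau\int_0^1(1-x)\psi(x)\,dx,\qquad
|\psi|^2=\int_0^1\psi\,\psi^\perp\ge0 .
\]
For $H(x,y)$ vanishing unless $x,y\le1/4$, put
\[
\mu(H)=-(H_x+H_y)(0,0),\qquad \Phi=H_{xx}-H_{yy},\qquad \Phi[f]=\int_0^\infty\Phi(\cdot,y)f(y)\,dy .
\]
Norms of $\Phi$ and $\Phi[f]$ are $L^2$ norms over $x,y\ge0$.

\begin{lemma}\label{gram}
The main part is a positive semidefinite form in such symbols. In it $\|[\psi]\|=|\psi|$, and
\begin{multline*}
\|[\psi\otimes H]-\mu(H)[\psi]\|^2\le|\psi|^2\big(\|\Phi\|^2+3\|\Phi[1+y]\|^2\big)\\
+\Big(3|\psi|\,\Big|\iint\Phi\,(1-x)(1+y)\Big|+\|\Phi[\psi^\perp(-y)]\|\Big)^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Let $C=(1/(x_i+x_j'))$ be a Cauchy matrix, $\rho(x)=1/x-1/x^2$ and $p_k=\sum(x_i^{-k}+x_i'^{-k})$. Bordering $C$ by a row $x$ and a column $y$, Cauchy's determinant gives
\[
\Big(\frac1{x+x_j'}\Big)_jC^{-1}\Big(\frac1{x_i+y}\Big)_i=\frac{1-f(x)/f(-y)}{x+y},\qquad f(x)=\prod_i\frac{x_i-x}{x_i'+x}.
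\]
Apply $(1+\partial_x)(1+\partial_y)$ at the origin. The right side becomes $(1-(1-p_1)^3-p_3)/3$. So, with $k(x,x')=1/(x+x')-\rho(x)\rho(x')/\tau$,
\begin{equation}\label{det}
3\tau\det k(x_i,x_j')=\big((1-p_1)^3+p_3+3\tau-1\big)\det C .
\end{equation}
With one row $z$ and one column $z'$, Lemma \ref{cubic} now gives the kernel $\hat\psi(z)\hat\psi(z')k(z,z')$. This is $|\psi|^2$.

For $[\Theta]$ use the rows $z,s,-\omega'$ and the columns $z',s',-\omega$. Comparing $\cZ$ with the product formula for $\det C$, the kernel is
\[
-(s^2-\omega^2)(s'^2-\omega'^2)\,\hat\Theta(z,s,\omega)\hat\Theta(z',s',\omega')\det k .
\]
Mixed terms with $[\psi]$ are the case $\omega=s$. Let $e_z$ be formal vectors with products $k(z,z')$. Expanding along the last row and column, $-\det k$ is the sum of the Gram kernels of
\[
k(s,-\omega)e_z-k(z,-\omega)e_s\qquad\text{and}\qquad(e_z\wedge e_s)\otimes e^*_\omega .
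\]
Here the $e^*_\omega$ have products $-k(-\omega,-\omega')$, which is the positive form $\int_0^\infty f^2+\tau^{-1}(\int_0^\infty(1+y)f)^2$. This proves positivity.

For $\Theta=\psi\otimes H$ we have $(s^2-\omega^2)\hat H=\hat\Phi$. So the second vector has square norm at most $|\psi|^2(\|\Phi\|^2+3\|\Phi[1+y]\|^2)$. Using $(s^2-\omega^2)/(s-\omega)=s+\omega$ and $1/(\omega-z)=\int_0^\infty e^{-(\omega-z)y}dy$, the first vector is
\[
\Big(\mu(H)+\frac1\tau\iint\Phi\,(1-x)(1+y)\Big)\psi+\Phi[\psi^\perp(-y)].\qedhere
\]
\end{proof}

\begin{lemma}\label{trunc}
The terms outside the main part are bounded by $10^{-200}$ times the product of the sizes of the two arguments. The size of $[\psi]$ is $\|\psi\|_\infty$, that of $[\psi\otimes H]$ is $\|\psi\|_\infty(|\mu(H)|+\|\Phi\|)$, and that of $[\psi\otimes H]-\mu(H)[\psi]$ is $\|\psi\|_\infty\|\Phi\|$. The supremum is over $\xi\ge-1/4$.
\end{lemma}

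\begin{proof}
Put $E=\exp\big(3K\sqrt{|\zeta|/w}+3K\sqrt{|\zeta'|/w}\big)$. On the new lines $|e^{-\zeta v}-1|\le e^{wv/4}\sqrt{2|\zeta|v}$. Hence $\int|\tilde a-2a|e^{3v}dv/v$ and $\sup|\tilde a-2a|$ are at most $\log E$. So $\beta^{\pm1}$ are Laplace transforms of measures of variation at most $E$. Also $|r|\le2$ and $|m|\le1$.

The factors $\beta$ multiply $\hat\psi$ by $\beta(z)$ and $\hat H$ by $\beta(s)/\beta(\omega)$. This preserves supports. It increases $\|\psi\|_\infty$ by a factor at most $E$, and $\|\Phi\|$ by a factor at most $E^2$. Let $\check\beta$ be the density of $\beta$ on $(0,\infty)$. Since
\[
\frac{\beta(s)-\beta(\omega)}{s-\omega}=-\iint\check\beta(x+y)e^{-sx-\omega y}dx\,dy,
\]
the change in $\mu(H)$ is at most $E\|\Phi\|(\int v|\check\beta|^2)^{1/2}$. Differentiating $\log\beta$ gives $|v\check\beta(v)|\le E\log E$, so this change is at most $E^3\|\Phi\|$.

As in \eqref{det}, the factor $(r-p_1)^3+p_3+m$ turns $\det C$ into a bordered determinant, with corner $(r^3+m)/3$ and border $r/x-1/x^2$. Each of its terms pairs the variables of $\psi$ and $\Phi$ with each other or with bounded functions, or produces $\mu(H)$. By Cauchy's inequality, the form at $(\zeta,\zeta')$ is at most $10^6|N_{\zeta,\zeta'}|E^{12}$ times the product of the sizes.

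Finally,
\[
\int_0^\infty a^2e^{wv/2}dv\le\Big(\sum_j\frac{K_j}{2\sqrt{3w_j/2}}\Big)^2<5.3\cdot10^{-5}.
\]
So each shifted variable contributes at most $\exp(-\frac w4(\eta-5.3\cdot10^{-5}))<e^{-110000}$ to $|N_{\zeta,\zeta'}e^{\eta(\zeta+\zeta')}|$. Also $|\vartheta(\zeta)|\le\exp(60K-42K\sqrt{|\zeta|/w})$, so integrating it against $E^{12}$ costs at most $e^{60000}$.
\end{proof}

From now on we compute main parts, omit the smoothing factors, and replace $\tau$ by $1/3$. The numerical bounds below leave room for these errors once $\eps_0$ and $\eps$ are small. The choice of $\eps_0$ is independent of $\delta$, since it only replaces $(U-\xi)_+^2$ by an average of small translates.

\subsection{The mollifier}
Let $F(v)$ be either $v_+^4$ or $v_+^4*b$, with Laplace transform $\tilde F$. For $u\le1/4$ put
\[
J_u=\frac{24}{F(u)F'(u)}\iint\frac{D(z)B(\omega)}{B(z)D(\omega)}\,
\frac{\tilde F(\omega)e^{Uz+u\omega}}{\omega^2(\omega^2-z^2)}\,g_{\eps_0}(z)g_\eps(\omega)\frac{dz\,d\omega}{(2\pi i)^2}.
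\]
Moving both lines to the right shows that $J_u$ has degree $U+u$. Let $G(u)=\Lambda J_uM_0(u)$ for the first choice of $F$, and $G(u)=\Lambda J_uM(u)$ for the second. Since $U+2u+\eta<0.991$, Lemma \ref{cubic} applies. In both cases $G(u)=[\Theta]$, where
\begin{equation}\label{Theta}
\hat\Theta=\hat\psi\hat H\frac{s^2}{s^2-z^2},\qquad \psi=(U-\xi)_+^2,\qquad H=\frac{F(u-x)F(u-y)}{2F(u)F'(u)}.
\end{equation}
Note that $P=[\psi]$ and $\mu(H)=1$. Direct calculation gives
\[
|\psi|>0.0457,\qquad \psi^\perp(-y)=(0.1368\ldots)+(0.8767\ldots)y+y^2 .
\]

\begin{lemma}\label{moll}
Let $H$ be any function vanishing unless $x,y\le u\le1/4$. Define $\Theta$ by the first formula in \eqref{Theta}, and put $H_v=H(\cdot+v,\cdot)$. Then
\[
\frac{\|[\Theta]-[\psi\otimes H]\|}{\|P\|}\le14.1u^2\|\Phi\|+14.6\int_0^uv|\mu(H_v)|\,dv .
\]
\end{lemma}

\begin{proof}
We have $z^2/(s^2-z^2)=\int_0^\infty z\sinh(zv)e^{-sv}dv$. Hence
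\[
\Theta-\psi\otimes H=\int_0^u\psi_v\otimes H_v\,dv,\qquad\psi_v(\xi)=\int_{-v}^v1_{\xi<U+t}\,dt .
\]
For $0.24\le T\le0.74$ we have $|1_{\xi<T}|^2=T-3(T-T^2/2)^2\le1/9$. So $|\psi_v|\le2v/3$. Also
\[
|\psi_v^\perp(-y)|=2v\,\big|1-3(1+y)(U-U^2/2-v^2/6)\big|\le0.78v\qquad(0\le y\le1/4).
\]
On $[0,1/4]$ we have $3\int(1+y)^2<0.954$ and $3\int(1-x)^2<0.579$. By Lemma \ref{gram} and Cauchy's inequality,
\[
\|[\psi_v\otimes H_v]\|\le\tfrac23v|\mu(H_v)|+1.287v\|\Phi\|.
\]
Integrate over $v$.
\end{proof}

\section{Long sums}
We prove (B). On each of three ranges of $u$ we find a multiple $G(u)$ of $M_0(u)$ or $M(u)$, and bound
\[
\operatorname{cost}=\big\|\max_u|G(u)-P|\big\|^2/\|P\|^2 .
\]

\subsection{The range $1/4\le u\le\ell$}
\begin{lemma}\label{top}
This range has cost at most $0.48$.
\end{lemma}

\begin{proof}
Put $\psi^u=(u-\xi)_+^2$ and
\[
N(u)=|\psi^u|^2=\frac{u^5}5-3\Big(\frac{u^3}3-\frac{u^4}{12}\Big)^2 .
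\]
For $u\le1-2\eta$ take $G(u)=\Lambda M_0(u)\sqrt{N(U)/N(u)}$, so that $G(U)=P$. We have $|\partial_u\psi^u|^2=4u^3/3-3(u^2-u^3/3)^2$. Writing $x=1-u$, Lemma \ref{gram} gives
\[
\frac{u\|G'(u)\|}{\|P\|}=u\Big(\frac{|\partial_u\psi^u|^2}{N}-\frac{N'^2}{4N^2}\Big)^{1/2}
=\frac{8\sqrt5\,x\sqrt{1+2x}}{3+15x+25x^2+5x^3}\le\min(0.73,6x).
\]
For the bound $0.73$, use $\sqrt{1+2x}\le(3+2x)/\sqrt8$ and $5x^3\ge(15x-5)/4$. These reduce it to the positivity of $\frac74-\frac{29}4x+\frac{23}3x^2$. In units of $\|P\|$, the path therefore has length at most $0.73\log1.96<0.492$ on $[1/4,U]$. On $[U,1-2\eta]$ its length is at most
\[
0.73\log\frac{0.88}{0.49}+6\int_{0.88}^1\frac{1-u}u\,du<0.475 .
\]

At $u=1-2\eta$ we deform $\Lambda$ linearly into $\Lambda^\flat$. We then continue with $\Lambda^\flat M_0(u)$ up to $u=\ell$, keeping the normalizing factor fixed. We claim that, for $u\le\ell$,
\begin{equation}\label{last}
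\|M_0'(u)\Lambda^\flat\|\le2.92,\qquad\|(\partial_u\Lambda_u)M_0(1-2\eta)\|\le2.92 .
\end{equation}
Apply Lemmas \ref{poisson} and \ref{euler}, taking the first factor as $A_1=A_2$. The second factor has variables $z_1,z_2$ with real part $5/2$. The factors $B$ and $g$ together have modulus at most $1.001$. The remaining rational function is, in each of the three terms,
\[
\frac{f_1(\alpha_1)f_1(\alpha_2)f_2(z_1)f_2(z_2)}{16(\pm\alpha_1\pm\alpha_2)(z_1+z_2)\prod_{i,j}(z_j\pm\alpha_i)}.
\]
Here $(f_1,f_2)$ is $(1,z^{-2})$ or $(\alpha^{-1},z^{-1})$. By Cauchy's inequality, the integral of $\prod|f|/\prod|z_j\pm\alpha_i|$ is at most
\[
\prod_{i=1,2}\iint\frac{|f_1(\alpha_i)f_2(z)|}{|z\pm\alpha_i|^2}\frac{|d\alpha_i\,dz|}{4\pi^2}
\le\frac{0.116}{\prod_i(5\pm2\re\alpha_i)} .
\]
Including the exponentials, the three terms total at most
\[
1.001\cdot0.116\Big(\frac{e^7}{7680}+\frac{e^6}{2560}+\frac{e^4}{960}\Big)<0.0416,
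\]
and $192\cdot0.0416<2.92^2$. The terms outside the main part are negligible as in Lemma \ref{trunc}, since $|\beta|\le E$ on these lines. This proves \eqref{last}.

Since $N(1-2\eta)>0.0124$, the two added pieces have total length less than $0.011$. Bound $|G-P|$ on each side of $U$ by the total variation. By Minkowski's inequality the cost is at most $0.492^2+0.486^2<0.48$.
\end{proof}

\subsection{The range $10^{-11}\le u\le1/4$}
\begin{lemma}\label{mid}
With $F=v_+^4$, this range has cost at most $0.42$.
\end{lemma}

\begin{proof}
Put $x_1=1-x/u$ and $y_1=1-y/u$. Then $\Phi=\frac3{2u}(x_1^2y_1^4-x_1^4y_1^2)$ on $[0,u]^2$. Let a dot denote $u\partial_u$. Integrating polynomials gives the following values, the decimals being rounded up.
\[
\begin{array}{c|ccccc}
&\|\cdot\|^2&\|\cdot[1]\|/u^{1/2}&\|\cdot[y]\|/u^{3/2}&\|\cdot[y^2]\|/u^{5/2}&\iint\cdot\,(1-x)(1+y)\\\hline
\Phi&2/245&0.0541&0.0213&0.0108&-u^2/60\\
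\dot\Phi&1/60&0.0709&0.0357&0.0277&-u^2/30
\end{array}
\]
For $u\le1/4$, the bound of Lemma \ref{gram} divided by $|\psi|^2$ is therefore at most $2/245+0.093u$ for $H$, and at most $1/60+0.208u$ for $\dot H$.

With $x_1=1-v/u$ we have $\mu(H_v)=(x_1^3+x_1^4)/2$. So $\int v|\mu(H_v)|dv=u^2/24$ and $\int v|\mu(\dot H_v)|dv=u^2/12$. Lemma \ref{moll} now gives
\[
\frac{\|G-P\|}{\|P\|}\le\sqrt{\tfrac2{245}}\,f(u),\qquad
\frac{\|\dot G\|}{\|P\|}\le\sqrt{\tfrac1{60}}\,f(u),\qquad f(u)=\sqrt{1+12.5u}+24u^2 .
\]
We have $f(1/4)^2<12.5$ and
\[
\int_{10^{-11}}^{1/4}f^2\frac{du}u<23.95+3.13+3.05+0.57=30.7 .
\]
By \eqref{sob} the cost is at most $13.6/245+30.7/\sqrt{7350}<0.42$.
\end{proof}

\subsection{The range $u\ge\delta$ near $0$}
Now let $F=v_+^4*b$ and $s_i=F^{(i+1)}/F^{(i)}$. The functions $F,\dots,F^{(4)}$ are log-concave. So the $s_i$ are decreasing, and $s_0\ge\dots\ge s_4$. Define $u_j$ by $s_0(u_j)=2w_j$.

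For $i\le2$, the function $e^{w_jv}F^{(i)}(v)$ is the convolution of $v_+^{k_j}$ with a positive measure. By Minkowski's inequality its $k_j$-th root is convex, so $-s_i'\le(s_i+w_j)^2/k_j$. Since $s_i'=s_i(s_{i+1}-s_i)$, induction on $i$ gives
\begin{equation}\label{kappa}
0\le-s_i'\le\kappa_js_i^2\quad\text{on }(0,u_j],\qquad\kappa_j=2.3/k_j,\quad i\le2 .
\end{equation}

Let $s=s_0(u)$. Then $u$ is the mode of the density proportional to $F(v)e^{-sv}$, which is a convolution of exponential densities. Its mean is $n/s$ and its variance is at most $n/s^2$, where $n=5+\sum K_is/(s+w_i)$. The mode of a unimodal law is within $\sqrt3$ standard deviations of the mean \cite{JR}. Thus $us\le n+\sqrt{3n}\le1.2k_{j+1}$ on $[u_{j+1},u_j]$. Integrating by parts,
\begin{equation}\label{sdu}
\int_{u_{j+1}}^{u_j}s_0\,du\le1.2(1+\log16)k_{j+1}<4.53k_{j+1}.
\end{equation}
In particular $u_0<10^{-6}$. Also $u_0\ge2\cdot10^{-10}$, because $F^{1/4}$ is convex and so $s_0\ge4/u$.

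\begin{lemma}\label{low}
The range $\delta\le u\le u_0$ has cost at most $0.03$.
\end{lemma}

\begin{proof}
Let $u\in[u_{j+1},u_j]$, $s=s_0(u)$ and $\kappa=\kappa_j$. Put $f=F''/F=s_0s_1$, $t=\log(F(u)/F(u-x))$ and $t'=\log(F(u)/F(u-y))$. Then
\[
\Phi=\frac{e^{-t-t'}}{2s}\big(f(u-x)-f(u-y)\big),\qquad dx\,dy\le\frac{dt\,dt'}{s^2}.
\]
By \eqref{kappa},
\[
s\le s_0(u-x)\le se^{\kappa t},\qquad 0\le\frac{df(u-x)}{dt}\le2\kappa s^2e^{2\kappa t}.
\]
Hence $|\Phi|\le\kappa s|t-t'|e^{-0.99(t+t')}$, and $\|\Phi\|\le0.362\kappa$. Next,
\[
\partial_u\Phi=\Phi\cdot\big(s_0(u-x)+s_0(u-y)-s-s_1(u)\big)+\frac{e^{-t-t'}}{2s}\big(f'(u-x)-f'(u-y)\big).
\]
The factor after $\Phi$ is at most $\kappa s(1+t+t')e^{\kappa(t+t')}$. Since $f'$ has one sign, the last term is at most $\kappa s^2e^{-0.99(t+t')}$ in modulus. So $\|\partial_u\Phi\|\le0.52\kappa s$.

By log-concavity, $|\mu(H_v)|\le e^{-0.99sv}$ and $|\partial_u\mu(H_v)|\le se^{-0.99sv}$. Moreover $s^{-2}<10^{-15}\kappa$ and $u<10^{-6}$. So Lemmas \ref{gram} and \ref{moll} give
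\begin{equation}\label{lowpt}
\|G-P\|\le0.37\kappa\|P\|,\qquad\|G'\|\le0.53\kappa s\|P\|.
\end{equation}
By \eqref{sob} and \eqref{sdu}, the cost is at most
\[
10^{-6}+0.2\cdot2.3^2\cdot4.53\sum_j\frac{k_{j+1}}{k_j^2}=10^{-6}+\frac{4.79\ldots}K\Big(\frac{2\pi^2}3-2\Big)<0.03.\qedhere
\]
\end{proof}

\subsection{Joining the ranges}
\begin{lemma}\label{join}
There is $c>0$, independent of $\eps$, such that with probability at least $0.045$ we have $|A|\ge c|\Lambda|$ and $|M(u)|\ge c|A|$ for all $\delta\le u\le\ell$.
\end{lemma}

\begin{proof}
The three costs total at most $0.93$. So with probability more than $0.051$ we have $|G-P|\le0.99|P|$ along all the paths. On this event $M_0$ has one sign on $[10^{-11},\ell]$, and $|\Lambda|\le200|\Lambda^\flat|$. Also $|M(u)J_u|\ge|A|/100$ on $[\delta,u_0]$.

Put $v_0=10^{-11}$, $s=2w$ and
\[
I=\int_0^{v_0}|M_0(v)|\,b(u_0-v)\,dv .
\]
The product $\Lambda J_{u_0}M_0(v)$ has the form \eqref{Theta} with $H=(v-x)_+^4F(u_0-y)/(2sF(u_0)^2)$. For this $H$,
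\[
2sF(u_0)\big(|\mu(H)|+\|\Phi\|\big)\le4v^3+sv^4+s^{-1/2}\big(6v^{5/2}+s^2v^{9/2}\big).
\]
By \eqref{kappa}, $24\,b(u_0-v)=F^{(5)}(u_0-v)\le s^5F(u_0)$. Since $sv_0=0.2$, Lemmas \ref{gram} and \ref{moll} give $\|\Lambda J_{u_0}I\|\le10^{-3}\|P\|$. Combining this with \eqref{lowpt}, we may discard probability $10^{-4}$ and assume $|\Lambda J_{u_0}I|\le|P|/4$ and $|G(u_0)|\ge3|P|/4$. Then $I\le|M(u_0)|/3$.

Say $M_0>0$ on $[v_0,\ell]$; the other sign is symmetric. For $u\ge u_0$, the ratio $\rho(v)=b(u-v)/b(u_0-v)$ increases with $v$, by log-concavity. Since $M=M_0*b$,
\[
M(u)\ge\rho(v_0)\Big(\int_{v_0}^{u_0}M_0(v)b(u_0-v)\,dv-I\Big)\ge\frac{\rho(v_0)}3|M(u_0)|,
\]
and $\rho(v_0)$ is bounded below for $u_0\le u\le\ell$.

It remains to bound $\max_{\delta\le u\le u_0}|J_u|$ and $|\Lambda^\flat/A|$. Since $2U+u_0+\eta<0.99$, Lemmas \ref{poisson} and \ref{euler} apply to $PJ_u$, $P\partial_uJ_u$ and $\Lambda\Lambda^\flat$. Their norms are bounded uniformly in $\eps$, because $\tilde F$ decays rapidly. So both quantities are bounded outside an event of probability $10^{-3}$.
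\end{proof}

\subsection{Proof of (B)}
Let $x$ be a half-integer, and write $y=\min(x,q/x)=e^{u\cL}$. Then $\delta\le u\le\ell$ whenever $y\ge X^{\delta/2}$. Perron's formula and the convexity bound give
\[
\frac{\cL S(x)}{2\sqrt x}=\frac1{2\pi}\int_{|t|\le\cL X^{2/3}}D(it)e^{iut}k_\pm(t)\,dt+O(X^{-1/8}).
\]
For $x\le\sqrt q$ the kernel is $k_+(t)=(1+2it/\cL)^{-1}$. For $x>\sqrt q$ we apply the functional equation and replace $t$ by $-t$. This gives a kernel $k_-$, independent of $q$, with $|k_-|=|k_+|$. Both kernels tend to $1$ pointwise. The same integral with kernel $g_\eps(it)$ represents $M(u)$. So $\cL S(x)/(2\sqrt x)$ differs from $M(u)$ by at most $\Delta+O(X^{-1/8})$, where
\[
\Delta=\int_{|t|\le\cL X^{2/3}}\max_\pm|k_\pm(t)-g_\eps(it)|\,|D(it)|\,dt .
\]

Let $D^\sharp$ be the series $D$ cut off smoothly between $X^{0.84}$ and $X^{6/7}$. Integrate $D(it+\xi)(q(1+|t|/\cL))^{\xi/2\cL}g(\xi)/\xi$ on both sides of $\xi=0$ and use the functional equation. This gives
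\[
|D(it)|\ll\sum_\pm\int_{(1/4)}|D^\sharp(\pm it+\xi)|\frac{|d\xi|}{(1+|\xi|)^{20}}+X^{-1}.
\]
Apply Lemma \ref{poisson}(b) and Lemma \ref{euler}(ii) to $D^\sharp$, with $Q=WM(u_0)^2$. For large $X$ we obtain
\[
\langle W|M(u_0)D(it)|^2\rangle\ll\cN h(t)^{-20},
\]
with a constant independent of $\eps$. By Minkowski's inequality,
\[
\|M(u_0)\Delta\|\ll\int_{-\infty}^\infty\frac{|1-g_\eps(it)|}{(2+|t|)^{10}}\,dt,
\]
which tends to $0$ with $\eps$. For small $\eps$ we therefore have $|M(u_0)|\Delta\le c^3|\Lambda A|/2$ outside probability $10^{-3}$. On the event of Lemma \ref{join} this implies $\Delta\le c|A|/2$. By \eqref{Asmall}, we may also assume $|A|>X^{-1/10}$. Then $S(x)$ has the sign of $M(u)$. The function $M$ is continuous and has no zero on $[\delta,\ell]$, so (B) follows. \qed

\section{Short sums}
We prove (C). Here we work with the unscaled variable $s$ of $L(s,\chi)$. Fix a small absolute constant $\theta>0$, and let $\delta<\theta/100$.

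\subsection{Reduction to the model}
Let $n\le100$ be even. Let $G$ be a Dirichlet polynomial of length at most $X^{1/(10n)}$, with coefficients at most $X^{o(1)}l^{-1/2}$. Lemmas \ref{poisson}(a) and \ref{euler}(iii) give
\begin{equation}\label{transfer}
\int|G|^nd\bP\ll\|G\|_{2n}^n+X^{-c},
\end{equation}
with constants independent of $\delta$ and $\theta$. All moments of $\mathbb P$ are non-negative. Hence
\begin{equation}\label{rankin}
\Big\|\sum_{l\le N}\gamma_l\chi(l)\Big\|_{2n}\le N^{\sigma}\|L(\sigma,\chi)\|_{2n}\qquad(|\gamma_l|\le1,\ \sigma>1/2).
\end{equation}
The same holds with both sides restricted to integers free of primes $p\le Z$.

For $x=q/y$ we use P\'olya's expansion \cite[Section 9.4]{MV}:
\[
S(q/y)=\frac{\sqrt q}\pi\sum_{l\le X^{2/3}}\chi(l)\frac{1-\cos(2\pi l/y)}l+O(X^{1/3}\log X).
\]
By \eqref{sieve} and Sobolev's inequality, a dyadic block $l\asymp N$ has a supremum over $y$ whose fourth moment over $\mathcal F(X)$ is at most $X^{o(1)}(1/N+N/X)$. Fix a smooth cutoff $V_0\ge0$, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. By (A), with probability $1-o(1)$ we have, for all $2\le y\le X^\delta$,
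\begin{equation}\label{polya}
\frac{\pi y}{\sqrt q}S(q/y)=\sum_l\chi(l)\frac{1-\cos(2\pi l/y)}{l/y}V_0(l/X^\theta)+O(X^{-\theta/10}).
\end{equation}

\subsection{The range $\log y\ll Z^{1/4}$}
Call $l$ \textit{rough} if it has no prime factor $p\le Z$. Use \eqref{rankin} for rough integers with $\sigma=0.55$, and \eqref{transfer} with $n=100$. Take a union bound over $N\ge Z$ and over $O(N)$ values of $\alpha$. With probability $1-o(1)$ we get
\begin{equation}\label{rough}
\Big|\sum_{1<l\le N,\ l\text{ rough}}\chi(l)e^{2\pi il\alpha}\Big|\le N^{3/5}\qquad(N\le2X^\theta,\ \alpha\in\mathbb R).
\end{equation}

Let $\Psi(y)$ count the $Z$-smooth integers up to $y$. For $y\ge Z$ let $\alpha_y$ be the associated saddle point; in our range $\alpha_y\ge3/4-o(1)$. By \cite[Th\'eor\`eme 2.4(i)]{BT}, $\Psi(y/d)\ll d^{-\alpha_y}\Psi(y)$ for $d\ge1$. By \cite[Theorems 1, 2]{HT},
\[
\Psi(y)\asymp y^{\alpha_y}\prod_{p\le Z}(1-p^{-\alpha_y})^{-1}(\log y\log Z)^{-1/2}.
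\]
With Rankin's trick when $\alpha_y\le1$, these give
\[
\Psi(y/d)\ll d^{-7/10}\Psi(y),\qquad\sum_{l>y,\ l\text{ smooth}}\frac yl\ll Z^{1/4}\Psi(y).
\]
The second bound is trivial if $\alpha_y>1$, and both are trivial if $1\le y<Z$. The first shows that a positive proportion of the smooth numbers up to $y$ are odd and exceed $y/C$.

Factor each integer into a smooth part and a rough part. In $S(y)$, the terms with rough part $1$ contribute $\gg\Psi(y)$. By \eqref{rough} the others contribute
\[
\ll\sum_{l\le y/Z,\ l\text{ smooth}}(y/l)^{3/5}\ll Z^{-1/10}\Psi(y).
\]
In \eqref{polya}, the terms with rough part $1$ are non-negative and contribute $\gg\Psi(y/2)$. By partial summation the others contribute
\[
\ll\sum_{l\text{ smooth}}\frac yl\min\big(Z^{-2/5},(l/y)^{2/5}\big)\ll Z^{-1/10}\Psi(y/2).
\]
So both sums are positive in this range.

\subsection{The saddle point}
Put
\[
f(s)=\prod_{2<p\le Z}(1-p^{-s})^{-1}\exp\sum_{p>Z}c_pp^{-1/2-s}.
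\]
Let $s_0=1/2+\sigma$ with $c/(\delta\cL)\le\sigma\le1/4$, and let $s=s_0+it$. Define
\begin{gather*}
\log y_\sigma=-\frac{f'}f(s_0),\qquad V=(\log f)''(s_0),\qquad\phi(t)=\frac{f(s)}{f(s_0)},\\
\lambda=\frac1\sigma+\log Z,\qquad\kappa=\frac V{\lambda^2},\qquad\varpi(t)=\min(2+|t|\lambda,\cL).
\end{gather*}
Since $1/\sigma\ll\log y_\sigma$ and $\log y_{1/4}\ll Z^{1/4}$, the points $y_\sigma$ sweep out the remaining range up to $X^\delta$.

The $c_p$ are decreasing, and $c_p\asymp\log^2(1/v_p)$ for small $v_p$. Consequently
\[
\kappa\gg\log^2(\sigma\cL),\qquad(\log f)'''(s)\ll\lambda V .
\]
Also $\kappa\ll\cL$ always, and $\kappa\ll\log^2(\sigma\cL)$ if $\sigma\le\cL^{-1/2}$. For $|t|\le c/\lambda$ it follows that
\[
\log\big(\phi(t)y_\sigma^{it}\big)=-Vt^2/2+O(\lambda V|t|^3).
\]

Let $T_0$ be a large fixed power of $\cL$. For $c/\lambda\le|t|\le T_0$, \eqref{VK} gives
\[
-\log|\phi(t)|\gg
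\begin{cases}\log^2(\sigma\cL)\log\varpi(t)&\text{if }\sigma\le\cL^{-1/2},\\\log^2\cL&\text{otherwise}.\end{cases}
\]
In the first case use the blocks with $\max(c/|t|,\cL^{1/4})\le\log Y\le\lambda$. In the second use $\log Y=\lambda$ if $\sigma\le1/\log Z$, and $Y=\sqrt Z$ if not. In particular $\int_{-T_0}^{T_0}|\phi|^2\ll1$ for small $\delta$. Since $f$ has non-negative coefficients, Wiener's majorant principle \cite[Chapter 7]{Mo} gives the same bound on every interval of length $T_0$.

Call a kernel $k(s)$ \textit{admissible} if $k(s_0)\asymp1$, if $k,k'\ll1$ on our line, and if $k\ll\cL^C\min(1/|t|,X/t^2)$. For such $k$, for small $\delta$, and for $|\log(y/y_\sigma)|\le2\sqrt V$, the estimates above give
\begin{gather}
\int k(s)\phi(t)y^{it}dt\asymp V^{-1/2},\label{s1}\\
\int|k(s)\phi(t)|\big(\min(1,|t|\lambda)+\kappa^{-1/2}\big)\varpi(t)^Cdt\ll V^{-1/2}\kappa^{-1/2}.\label{s2}
\end{gather}
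For \eqref{s2} only the upper bounds on $|k|$ are needed.

Let $Q(s)=L(s,\chi)/f(s)$, in the model $\mathbb P$. For two points on our line, $\log Q(s)-\log Q(s')$ is a sum of independent terms. Its random part is subgaussian, with variance $\ll\sum_p|p^{-s}-p^{-s'}|^2$. Its mean is $\ll\sum_p\min(1,|t-t'|\log p)p^{-1-2\sigma}$. Hence
\[
\|Q(s)/Q(s')-1\|_8\ll\min(1,|t-t'|\lambda)\,\varpi(t-t')^C .
\]
Likewise the moments of $Q(s)^{\pm1}$ are $\ll\cL^C$. Define
\[
m_\sigma=\int\frac{\phi(t)y_\sigma^{it}}{Q(s)}\frac{dt}{s^2}\Big/\int\phi(t)y_\sigma^{it}\frac{dt}{s^2}.
\]
This is a real Dirichlet polynomial of length $y_\sigma$. By \eqref{s1} and \eqref{s2},
\begin{equation}\label{msigma}
\|Q(s)m_\sigma-1\|_8\ll\big(\min(1,|t|\lambda)+\kappa^{-1/2}\big)\varpi(t)^C .
\end{equation}

\subsection{Proof of (C)}
Consider $\Sigma(y)=\sum\chi(l)\omega(l/y)$ for two weights $\omega$. The first is $1_{[0,1]}$ smoothed at scale $1/X$, so that $\Sigma(y)=S(y)$ at our half-integers. The second is $(1-\cos2\pi v)V_0(v/T)/v$, where $T$ is a large power of $\cL$. Both have admissible Mellin transforms $k$. Let $\Sigma_f(y)$ be the same sum formed with the coefficients of $f$. On the window $|\log(y/y_\sigma)|\le2\sqrt V$, \eqref{s1} gives $\Sigma_f(y)\asymp y^{s_0}f(s_0)V^{-1/2}$.

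Let $L^*$ and $f^*$ be the series $L$ and $f$ cut off smoothly, in $\log l$, between $X^\theta$ and $X^{2\theta}$. On the window,
\[
\Big|\frac{m_\sigma\Sigma(y)}{\Sigma_f(y)}-1\Big|\ll\frac{\sqrt V}{f(s_0)}\int|k(s)|\,|m_\sigma L^*(s)-f^*(s)|\,dt .
\]
The cutoff is a convolution in $t$ with a Schwartz kernel of width $1/\cL$, and this convolution preserves the upper bounds on $|k|$. By Minkowski's inequality, \eqref{transfer}, \eqref{msigma} and \eqref{s2}, the right side has $L^4(\bP)$ norm $\ll\kappa^{-1/2}$. So, outside probability $O(\kappa^{-2})$, the sum $\Sigma$ has the sign of $m_\sigma$ throughout the window, and $|m_\sigma\Sigma|\ge\Sigma_f/2$.

Take values of $\sigma$ spaced $V^{-1/2}$ apart, so that consecutive windows overlap. The total exceptional probability is
\[
\ll\int_{c/(\delta\cL)}^{1/4}\kappa^{-3/2}\lambda\,d\sigma\ll\log^{-2}(1/\delta)+o(1).
\]
Outside this event each $\Sigma$ keeps one sign across all the windows. There are $\cL^{O(1)}$ windows. So with probability $1-o(1)$ we also have $|m_\sigma|\le\cL^C$ for all of them. Then
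\[
|\Sigma(y)|\ge y^{s_0}f(s_0)\cL^{-C'},
\]
with $C'$ independent of $T$.

It remains to compare the second sum with \eqref{polya}. Their difference splits into blocks $l\asymp N$ with $yT\le N\le2X^\theta$. Let $Y\le y\le2Y$. By \eqref{rankin}, \eqref{transfer} and Sobolev's inequality, the supremum of such a block over $y$ has $L^8(\bP)$ norm
\[
\ll(N/Y)^{1/8}(Y/N)N^{s_0}f(s_0)\cL^C\le(N/Y)^{-1/8}Y^{s_0}f(s_0)\cL^C .
\]
If $T$ is a large enough power of $\cL$, these blocks are negligible for all $\sigma,Y,N$, with probability $1-o(1)$. So is the error term in \eqref{polya}.

Thus $S(y)$ and $S(q/y)$ each keep one sign across the windows. The last window lies in the range of Section 6.2, so both signs are positive. This proves (C), and completes the proofs of Lemma \ref{tech} and Theorem \ref{main}. \qed

\end{document}
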